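\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\comi}[1]{\langle#1\rangle}
\newcommand{\CT}{\mathcal T}

\begin{document}

\title[Backward uniqueness for kinetic equations]{Backward uniqueness for kinetic equations with velocity diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether a solution of a spatially inhomogeneous kinetic equation with velocity diffusion is determined by its value at a later time. For the Landau equation with hard potentials or Maxwell molecules, we prove that every smooth solution with Gaussian decay and without vacuum is analytic in time, whatever its size. Backward uniqueness and H\"older stability follow. The same holds for the non-cutoff Boltzmann equation near Maxwellians when $\gamma+2s\geq2$. For linear equations the answer is negative: the Lions--Malgrange theorem fails for Kolmogorov operators with $C^\infty$ coefficients. For a diffusion of order $2s\leq1$ with a potential, we show that the exact threshold is the Gevrey index $1/(2s)$.
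\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Collisional kinetic equations are irreversible, and it is natural to ask whether they forget their initial data in finite time. Can two different solutions merge? Can a solution reach equilibrium exactly? For parabolic equations this is excluded by the backward uniqueness theorem of Lions--Malgrange \cite{LM}. That theorem requires only that the diffusion coefficients be Lipschitz in time and the lower order coefficients bounded, so it applies to the difference of two smooth solutions of a nonlinear problem.

The classical proofs break down for kinetic equations, because the commutator of the transport operator with the velocity diffusion contains a spatial derivative. Wang--Zhang \cite{WZ} obtained backward uniqueness for Kolmogorov operators whose coefficients do not depend on the position. To our knowledge the question has remained open for coefficients depending on the position, and for the inhomogeneous Landau and non-cutoff Boltzmann equations.

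In this paper we answer the linear question negatively. We answer the nonlinear one positively for the Landau equation with hard potentials, and for the Boltzmann equation in a restricted range. The positive results rest on the time-weighted induction by which Duan--Li--Liu \cite{DLL} proved Gevrey smoothing in space and velocity. We adapt it to the time variable.

\subsection{Landau and Boltzmann equations}
Let $\T=\R/2\pi\mathbb Z$ and $\CT=\partial_t+v\cdot\nabla_x$. We consider
\begin{equation}\label{eq}
\CT F=Q(F,F),\qquad (x,v)\in\T^3\times\R^3 .
\end{equation}
The Landau operator is
\[
Q(G,F)=\nabla_v\cdot\big(\bar a[G]\nabla_vF-\bar b[G]F\big),
\]
where
\[
\bar a[G]=\big(|z|^\gamma(|z|^2I-z\otimes z)\big)*G,\qquad \bar b[G]=-2\big(|z|^\gamma z\big)*G .
\]
The Boltzmann operator is
\[
Q(G,F)=\int_{\R^3}\int_{\mathbb S^2}|v-v_*|^\gamma b(\cos\theta)\big[G(v_*')F(v')-G(v_*)F(v)\big]\,d\omega\,dv_* .
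\]
Here $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\omega$, and $\theta$ is the angle between $\omega$ and $v-v_*$. We assume that $b$ is supported in $\theta\leq\pi/2$ and that $\sin\theta\,b(\cos\theta)\approx\theta^{-1-2s}$ there, with $0<s<1$.

Both operators commute with translations in $v$, and both satisfy
\begin{equation}\label{scal}
Q\big(G(\cdot/r),F(\cdot/r)\big)(v)=r^{\gamma+3}Q(G,F)(v/r),\qquad r>0 .
\end{equation}
We write $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\comi v=(1+|v|^2)^{1/2}$.

\subsection{Norms, spaces and results}

\begin{definition}\label{defreg}
A smooth solution $F\geq0$ of \eqref{eq} on $[0,T]$ is \emph{regular with rate} $\kappa_0>0$ if there are constants $m_0>0$ and $C_\alpha$ such that
\[
\int_{\R^3}F\,dv\geq m_0,\qquad |\partial_{t,x,v}^\alpha F|\leq C_\alpha e^{-\kappa_0|v|^2}\quad\text{for all }\alpha\in\mathbb Z_+^7 .
\]
\end{definition}

Nothing is assumed about the growth of $C_\alpha$. We treat two cases.
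\begin{itemize}
\item[(L)] $Q$ is the Landau operator with $\gamma\geq0$, and $F$ is regular with some rate.
\item[(B)] $Q$ is the Boltzmann operator with $0\leq\gamma\leq1$ and $\gamma+2s\geq2$. The solution $F$ is regular with every rate $\kappa_0<1/4$, and $\sup_{t,x}\norm{\mu^{-1/2}(F-\mu)}_{L^2_v}\leq\eps_0$, where $\eps_0$ is a small constant depending only on the kernel.
\end{itemize}

\begin{theorem}\label{thm1}
Let $F_1,F_2$ be two solutions of the same equation on $[0,T]$, both in case {\rm(L)} or both in case {\rm(B)}. There is $\kappa>0$ such that the following hold.
\begin{enumerate}
\item[(i)] For every $\delta\in(0,T)$ there is $C$ such that, for $j=1,2$,
\begin{equation}\label{ana}
\sup_{\delta\leq t\leq T}\norm{e^{\kappa|v|^2}\partial_{t,x,v}^\alpha F_j(t)}_{L^2_{x,v}}\leq C^{|\alpha|+1}|\alpha|!,\qquad\alpha\in\mathbb Z_+^7 .
\end{equation}
\item[(ii)] If $F_1(T)=F_2(T)$, then $F_1=F_2$ on $[0,T]$.
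\item[(iii)] For $0<t<t_*<T$ there are $C>0$ and $\vartheta\in(0,1)$ such that
\[
\norm{e^{\kappa|v|^2}(F_1-F_2)(t)}_{L^2_{x,v}}\leq C\norm{e^{\kappa|v|^2}(F_1-F_2)(t_*)}_{L^2_{x,v}}^{\vartheta}.
\]
\end{enumerate}
Besides the kernel and the times involved, the constants depend only on $\kappa_0$, $m_0$ and the $C_\alpha$ with $|\alpha|\leq3$.
\end{theorem}

In particular, a regular solution of the Landau equation with $\gamma\geq0$ never becomes a global Maxwellian unless it was one from the start. Case (L) involves no smallness. It is the setting of the large-data theory, where control of the hydrodynamic quantities is known to produce Gaussian bounds and smoothness for $0<\gamma\leq1$ \cite{Sn}. Case (B) contains the low-regularity solutions of \cite{DLSS,DLL} at positive times; see Remark \ref{remB}.

Our second result shows that Theorem \ref{thm1}(ii) is not an instance of a linear theorem of Lions--Malgrange type. For a function $g$ on $[-1,0]\times\T^d\times\R^d$ and $\sigma\geq1$, put
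\[
g^\sharp(t,x,v)=g(t,x+tv,v),\qquad \norm g_\sigma=\sum_{\alpha}\frac{\norm{\partial_{t,x,v}^\alpha g^\sharp}_{L^\infty}}{(\alpha!)^\sigma}.
\]
This is a Gevrey norm in which, as usual in kinetic theory, time derivatives are taken along the characteristics: $\partial_tg^\sharp=(\CT g)^\sharp$. By the Leibniz formula, $\norm{gh}_\sigma\leq\norm g_\sigma\norm h_\sigma$.

\begin{theorem}\label{thm2}
Let $d\geq1$, $0<s\leq1$ and $\eps>0$. All equations are posed on $[-1,0]\times\T^d\times\R^d$.
\begin{enumerate}
\item[(i)] Let $\sigma>\max\{1,\frac1{2s}\}$. There are a complex potential $c$ with $\norm c_\sigma\leq\eps$ and a bounded classical solution of
\begin{equation}\label{frac}
\CT u+(-\Delta_v)^su=cu
\end{equation}
such that $u(0)=0$ and $u(t)\not\equiv0$ for every $t<0$.
\item[(ii)] Let $d\geq2$ and $\sigma>1$. There are a real symmetric matrix $A$ with $\norm{A-I}_\sigma\leq\eps$ and a real, bounded, smooth solution of
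\begin{equation}\label{kolm}
\CT u=\nabla_v\cdot(A\nabla_vu)
\end{equation}
such that $u(0)=0$ and $u(t)\not\equiv0$ for every $t<0$.
\item[(iii)] Let $s\leq\frac12$, and let $c$ be continuous with $|\partial_{x,v}^\alpha c|\leq C^{|\alpha|+1}(\alpha!)^{1/(2s)}$ for all $\alpha$. Then every bounded continuous distributional solution of \eqref{frac} with $u(0)=0$ vanishes identically.
\end{enumerate}
\end{theorem}

Adding a constant to $u$ in (ii) gives a positive solution that reaches equilibrium in finite time. The lack of decay in $v$ is not essential when $s=1$: the function $e^{-\comi v}u$ solves an equation of the same kind with additional bounded analytic lower order coefficients.

Three cases are not settled here: the Landau equation with $\gamma<0$; the Boltzmann equation with $\gamma+2s<2$, which includes the inverse power laws; and the endpoint $\sigma=1$ in \eqref{frac} for $s>1/2$ and in \eqref{kolm}.

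\subsection{Related literature}
For parabolic equations, backward uniqueness is proved in \cite{LM,BT}. Counterexamples go back to Miller \cite{Mi}, following Pli\'s \cite{Pl}, and were refined by Mandache \cite{Ma}. They need coefficients that are not Lipschitz in time. Theorem \ref{thm2} borrows their device of replacing one Fourier mode by the next. In our construction the transport operator, rather than the roughness of the coefficients, drives the replacement. The algebraic step leading to a real diffusion matrix is in the spirit of \cite{Ma,Fi}.

The smoothing effect in $(x,v)$ is well studied near Maxwellians. The Gevrey index $\frac{1+2s}{2s}$ of \cite{DLL} was lowered to $\max\{1,\frac1{2s}\}$ by Chen--Li--Xu \cite{CLX}, which is also the index in Theorem \ref{thm2}. Cao--Li--Xu \cite{CaLX} proved analyticity for the Landau equation with hard potentials. Soft potentials and the radius of analyticity are treated in \cite{HJL,LLW}. Analyticity in time was obtained by Xu--Xu \cite{XX} for the spatially homogeneous Landau equation near equilibrium, where the transport term is absent. The point of \eqref{ana} is the time variable, which is what backward uniqueness requires.

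\subsection{Strategy of the proof}
The scheme of \cite{DLL} has three steps. One multiplies each derivative by a time weight vanishing at $t=0$. One moves the derivatives through $Q$ by its symmetries and the Leibniz formula. One then closes an induction on the order by the trilinear estimate.

For the weighted derivative $\phi(t)\partial_t$, the commutator with $\CT$ is $\phi'\partial_t$. Through the equation this produces $v\cdot\nabla_x$, which the dissipation does not control. We therefore add a dilation in velocity:
\[
Z=\phi\,\partial_t-\phi'\,v\cdot\nabla_v,\qquad[\CT,Z]=\phi'\,\CT-\phi''\,v\cdot\nabla_v .
\]
No spatial derivative appears apart from $\CT$ itself, and by \eqref{scal} the field $Z$ obeys a Leibniz formula on $Q$. The remainder $v\cdot\nabla_v$ is controlled by the dissipation under the conditions on $\gamma$ and $s$ in (L) and (B).

We organize the induction by expanding a family of changes of variables in a parameter. This is the parameter trick of Angenent \cite{An}. The translations in our family correspond to the vector fields of \cite{CaLX,CLX}. Time-dependent rescalings of kinetic equations are classical; see for instance \cite{DR}.

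For Theorem \ref{thm2} we use the modes $e^{ik(x-(t-t_0)v)}$, which are damped at the rate $|k(t-t_0)|^{2s}$. Near its focusing time $t_0$, a mode of high frequency decays more slowly than a lower mode that focused earlier. It can therefore overtake that mode, even if it starts exponentially smaller. This cannot happen for the heat equation. We arrange infinitely many such events in finite time.

\subsection{Arrangement of the paper}
Section \ref{s2} collects three estimates on the collision operators. Theorem \ref{thm1} is proved in Section \ref{s3}. The counterexamples of Theorem \ref{thm2} are constructed in Section \ref{s4}, and its last assertion is proved in Section \ref{s5}.

\section{Preliminaries}\label{s2}

Given a weight $w=w(0)e^{\kappa|v|^2}$, we set
\[
\Gamma(g,h)=w\,Q(g/w,h/w),\qquad Sh=\nabla_vh-2\kappa vh,\qquad Rh=v\cdot Sh .
\]
Thus $Sh=w\nabla_v(h/w)$. In this section $(\cdot,\cdot)$ and $\norm\cdot$ refer to $L^2_v$, and all functions are real.

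\begin{proposition}\label{prop2}
In each of the cases {\rm(L)} and {\rm(B)}, there are a weight $w$ with $0<\kappa<\kappa_0$ and a Hilbert norm $|\cdot|_D$, with $\norm h\leq C|h|_D\leq C'\norm{\comi v^Nh}_{H^1}$ for some $N$, such that
\begin{align}
|(\Gamma(g,h),k)|&\leq C\norm g\,|h|_D|k|_D,\label{H1}\\
(\Gamma(wF(t,x),h),h)&\leq-c|h|_D^2+C\norm h^2,\label{H2}\\
|(Sh,k)|+|(Rh,k)|&\leq C|h|_D|k|_D\label{H3}
\end{align}
for all $g,h,k\in\mathscr S(\R^3)$, uniformly in $(t,x)$. In case {\rm(L)} any sufficiently small $\kappa$ will do. In case {\rm(B)} the weight depends only on the kernel.
\end{proposition}

\begin{proof}[Proof in case {\rm(L)}]
Take $w=e^{\kappa|v|^2}$ and
\[
|h|_D^2=\int\comi v^\gamma\big(|\nabla h|^2+|v\wedge\nabla h|^2+\comi v^2h^2\big)dv .
\]
Since $\gamma\geq0$, we have $\norm{Sh}+\norm{\comi vh}\leq C|h|_D$, which gives \eqref{H3}.

With $G=g/w$, integration by parts yields
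\begin{equation}\label{form}
(\Gamma(g,h),k)=-\int\big(\bar a[G](\nabla h-2\kappa vh)-\bar b[G]h\big)\cdot(\nabla k+2\kappa vk)\,dv .
\end{equation}
Writing $z=v-v_*$, we have
\[
\bar a[G]\xi\cdot\xi'=\int|z|^\gamma(z\wedge\xi)\cdot(z\wedge\xi')\,G(v_*)\,dv_*,\qquad|z\wedge\xi|\leq|v\wedge\xi|+|v_*||\xi| .
\]
Let $M=\int\comi{v_*}^{\gamma+2}|G|\,dv_*$, so that $M\leq C_\kappa\norm g$. Then
\[
|\bar a[G]\xi\cdot\xi'|\leq CM\comi v^\gamma(|\xi|+|v\wedge\xi|)(|\xi'|+|v\wedge\xi'|),\qquad|\bar b[G]|\leq CM\comi v^{\gamma+1}.
\]
Since $v\wedge(\nabla h\pm2\kappa vh)=v\wedge\nabla h$, the estimate \eqref{H1} follows from \eqref{form}.

For \eqref{H2} we use the ellipticity argument of \cite{DV}. Write $\bar a=\bar a[F]$ and $\bar b=\bar b[F]$. By Definition \ref{defreg} there are $r_0,R_0,\delta_0>0$ such that, for each $(t,x)$, we have $F\geq\delta_0$ on some ball of radius $r_0$ contained in $B(0,R_0)$. Given $v$, this ball contains a ball $B'=B(v_1,r_0/4)$ at distance at least $r_0/4$ from $v$. On $B'$ we have $|z|\geq c\comi v$, and by symmetry
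\[
\int_{B'}|z\wedge\xi|^2dv_*=|B'|\,|(v-v_1)\wedge\xi|^2+c\,r_0^5|\xi|^2 .
\]
Therefore
\[
\bar a\xi\cdot\xi\geq c\comi v^\gamma(|\xi|^2+|v\wedge\xi|^2),\qquad\int|z|^{\gamma+2}F(v_*)\,dv_*\geq c\comi v^{\gamma+2}.
\]
As $z\cdot v=|z|^2+z\cdot v_*$, the second bound gives $\bar b\cdot v\leq-c\comi v^{\gamma+2}+C\comi v^{\gamma+1}$. We also have $\bar av\cdot v\leq C\comi v^{\gamma+2}$ and $|\nabla\cdot\bar b|\leq C\comi v^\gamma$. None of these constants depends on $\kappa$. By \eqref{form},
\[
(\Gamma(wF,h),h)=-\int\bar a\nabla h\cdot\nabla h+\int\Big(4\kappa^2\,\bar av\cdot v+2\kappa\,\bar b\cdot v-\frac12\nabla\cdot\bar b\Big)h^2 .
\]
For small $\kappa$ the last bracket is at most $-c\kappa\comi v^{\gamma+2}+C_\kappa$. This proves \eqref{H2}.
\end{proof}

\begin{proof}[Proof in case {\rm(B)}]
First let $w=\mu^{-1/2}$, and let $|\cdot|_D$ be the triple norm of \cite{AMUXY}, which is equivalent to the anisotropic norm of \cite{GS}. We use three known facts, from \cite[Theorem 2.1]{GS} and \cite[Section 2]{AMUXY}; see also \cite[Sections 1.2 and 2]{DLL}. They are the trilinear estimate \eqref{H1}, the coercivity estimate
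\begin{equation}\label{coer}
\big(\Gamma(\sqrt\mu,h)+\Gamma(h,\sqrt\mu),h\big)\leq-c|h|_D^2+C\norm h^2,
\end{equation}
and the comparison
\begin{equation}\label{comp}
\norm{\comi v^{\gamma/2}h}_{H^s}+\norm{\comi v^{s+\gamma/2}h}\leq C|h|_D\leq C'\norm{\comi v^{s+\gamma/2}h}_{H^s}.
\end{equation}
By \eqref{H1}, the term $\Gamma(h,\sqrt\mu)$ can be dropped from \eqref{coer} after changing the constants. Using \eqref{H1} again, we get \eqref{H2} whenever $\norm{wF-\sqrt\mu}\leq\eps_1$, for a fixed small $\eps_1$.

Our assumptions give $s\geq1/2$ and $s+\gamma/2\geq1$. Interpolating between the two norms on the left of \eqref{comp}, with parameter $1/(2s)$, we control $\norm{\comi v^{s+\gamma/2-1/2}h}_{H^{1/2}}$. Hence
\[
\norm{\comi v^{1/2}h}_{H^{1/2}}+\norm{\comi vh}\leq C|h|_D .
\]
Put $\tilde h=\comi v^{1/2}h$ and $\tilde k=\comi v^{1/2}k$. Then
\[
(v\cdot\nabla h,k)=\big(\nabla\tilde h,\comi v^{-1}v\,\tilde k\big)+O(\norm h\norm k).
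\]
Multiplication by $v/\comi v$ is bounded on $H^{1/2}$, so this is $O(|h|_D|k|_D)$. The term $(\nabla h,k)$ is bounded by the $H^{1/2}$ norms of $h$ and $k$, and the remaining terms of \eqref{H3} by $C\norm{\comi vh}\norm{\comi vk}$.

It remains to make $\kappa$ smaller than $1/4$. By \eqref{scal}, all of the above holds with $\mu$ replaced by $\mu_\Theta=\mu(\cdot/\sqrt\Theta)$ and with the dilated norm, uniformly for $1\leq\Theta\leq2$. For $w=\mu_\Theta^{-1/2}$ we have $\kappa=1/(4\Theta)$. Since $\mu\leq\mu_\Theta$,
\[
\norm{wF-\sqrt{\mu_\Theta}}\leq\eps_0+\norm{\mu_\Theta^{-1/2}(\mu-\mu_\Theta)}.
\]
The last term tends to $0$ as $\Theta\to1$. It suffices to take $\eps_0=\eps_1/2$ and $\Theta>1$ close to $1$.
\end{proof}

\begin{remark}\label{remB}
Let $F=\mu+\sqrt\mu f$ be a solution from \cite[Theorem 1.1]{DLL}, with small data in the Wiener space $L^1_kL^2_v$, and let $\gamma+2s\geq2$. Then $\sup_{t,x}\norm f_{L^2_v}$ is small, and all $(x,v)$-derivatives of $f$ are bounded for $t\geq\delta>0$. So the $(x,v)$-derivatives of $F$ are $O(e^{-\kappa_0|v|^2})$ for every $\kappa_0<1/4$. This class of functions is preserved by $Q$, by the Leibniz formula, \eqref{H1} for all $\Theta\in(1,2]$, and the Sobolev embedding. The equation then gives the same bounds for time derivatives. Thus $F$ is in case (B) on every interval $[\delta,T]$.
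\end{remark}

\section{Analytic smoothing effect in time variable}\label{s3}

Let $F$ be in case (L) or (B), and let $w$ be given by Proposition \ref{prop2}. Fix $\delta\in(0,T)$. The main step is the following estimate.

\begin{theorem}\label{thm3}
There is $\rho>0$ such that, for all $t_1\in[\delta,T)$, all $m\geq1$ and all $(y_0,y,z)\in\R\times\R^3\times\R^3$ of length at most one,
\[
\norm{w\,(y_0\partial_t+y\cdot\nabla_x+z\cdot\nabla_v)^mF(t_1)}_{L^2_{x,v}}\leq\rho^{-m}m! .
\]
\end{theorem}

In the rest of this section, constants are independent of $m$, $t_1$ and $(y_0,y,z)$.

\subsection{Time weights and deformed solutions}
On $[0,t_1]$ we use the weights
\[
\phi(t)=3\frac{t^2}{t_1^2}-2\frac{t^3}{t_1^3},\qquad\psi(t)=\frac{t^2(t-t_1)}{t_1^2}.
\]
Both vanish to second order at $t=0$. At $t=t_1$ we have $(\phi,\phi')=(1,0)$ and $(\psi,\psi')=(0,1)$. For small real $\lambda$, put
\[
\tau=t+\lambda y_0\phi,\qquad\xi=\lambda(y\phi+z\psi),\qquad F_\lambda(t,x,v)=F\Big(\tau,\ x+\xi,\ \frac{v+\xi'}{\tau'}\Big),
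\]
where primes denote derivatives in $t$. Then $\tau$ is increasing and maps $[0,t_1]$ into $[0,T]$, and
\begin{equation}\label{ends}
F_\lambda(0,x,v)=F(0,x,v),\qquad F_\lambda(t_1,x,v)=F(t_1+\lambda y_0,\ x+\lambda y,\ v+\lambda z).
\end{equation}

\begin{lemma}\label{lemdef}
We have
\begin{equation}\label{defeq}
\CT F_\lambda=p\,Q(F_\lambda,F_\lambda)+(E+rv)\cdot\nabla_vF_\lambda,
\end{equation}
where $p=(\tau')^{-\gamma-2}$, $r=-\tau''/\tau'$ and $E=\xi''+r\xi'$. The Taylor coefficients of these functions in $\lambda$ satisfy, for some constant $B$,
\[
p_0=1,\quad r_0=0,\quad E_0=0,\qquad|p_n|+|r_n|+|E_n|\leq B^n\quad(n\geq1).
\]
\end{lemma}

\begin{proof}
Let $V=(v+\xi')/\tau'$. Then $v+\xi'=\tau'V$ and $\partial_tV=(\xi''-\tau''V)/\tau'$. By the chain rule,
\[
\CT F_\lambda=\tau'\,(\CT F)(\tau,x+\xi,V)+(\xi''-\tau''V)\cdot\nabla_vF_\lambda .
\]
By \eqref{eq}, \eqref{scal} and translation invariance,
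\[
(\CT F)(\tau,x+\xi,V)=(\tau')^{-\gamma-3}Q(F_\lambda,F_\lambda)(t,x,v).
\]
This gives \eqref{defeq}. The first two derivatives of $\phi$ and $\psi$ are bounded in terms of $\delta$ and $T$. So $p$, $r$ and $E$ are holomorphic and uniformly bounded in a fixed disc $|\lambda|\leq\lambda_0$, and Cauchy's estimates apply.
\end{proof}

Since $\kappa<\kappa_0$, the function $wF_\lambda$ is smooth in $(\lambda,t,x)$ with values in $\mathscr S(\R^3_v)$ for small $\lambda$. We define
\[
f_m=\frac w{m!}\,\partial_\lambda^mF_\lambda\big|_{\lambda=0},\qquad m\geq0 .
\]
Each $f_m$ is smooth in $(t,x)$ with values in $\mathscr S(\R^3_v)$, so all the computations below are justified. We have $f_0=wF$. For $m\geq1$, \eqref{ends} and \eqref{defeq} give
\begin{equation}\label{hier}
\CT f_m-\Gamma(f_0,f_m)-\Gamma(f_m,f_0)=N_m,\qquad f_m(0)=0,
\end{equation}
with
\[
N_m=\sum_{j=1}^{m-1}\Gamma(f_j,f_{m-j})+\sum_{n=1}^m\Big[p_n\sum_{j=0}^{m-n}\Gamma(f_j,f_{m-n-j})+(E_n\cdot S+r_nR)f_{m-n}\Big].
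\]
Only $f_0,\dots,f_{m-1}$ occur in $N_m$.

\subsection{Energy estimates}
Let $D'$ denote the dual of $D$ for the $L^2_v$ pairing. On the time interval $[0,t_1]$ we set
\[
[h]=\norm h_{L^\infty_tH^2_xL^2_v}+\norm h_{L^2_tH^2_xD},\qquad\norm N_*=\norm N_{L^2_tH^2_xD'}.
\]
The embeddings $H^2(\T^3)\subset L^\infty$ and $H^1(\T^3)\subset L^4$ hold for Hilbert space valued functions. Together with the Leibniz formula in $x$, \eqref{H1} and \eqref{H3}, they give
\begin{equation}\label{bil}
\norm{\Gamma(g,h)}_*\leq C[g][h],\qquad\norm{Sh}_*+\norm{Rh}_*\leq C[h].
\end{equation}

\begin{lemma}\label{lemen}
For every $m\geq1$ we have $[f_m]\leq C\norm{N_m}_*$.
\end{lemma}

\begin{proof}
For $k=0,1,2$ put
\[
\mathcal E_k=\sum_{|\alpha|=k}\norm{\partial_x^\alpha f_m}^2_{L^2_{x,v}},\qquad\mathcal D_k=\sum_{|\alpha|=k}\norm{\partial_x^\alpha f_m}^2_{L^2_xD}.
\]
Apply $\partial_x^\alpha$ to \eqref{hier} and pair the result with $\partial_x^\alpha f_m$. The term $\Gamma(f_0,\partial_x^\alpha f_m)$ is handled by \eqref{H2}. For the other collision terms we use \eqref{H1}, together with the fact that $|\partial_x^\beta f_0|_D$ is bounded uniformly in $(t,x)$ for $|\beta|\leq2$. We obtain
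\[
\frac12\mathcal E_k'+c\,\mathcal D_k\leq C\mathcal E_k+C\mathcal D_k^{1/2}\Big(\sum_{l<k}\mathcal D_l^{1/2}+\sum_{l\leq k}\mathcal E_l^{1/2}+\norm{N_m}_{H^2_xD'}\Big).
\]
Since $\mathcal E_l\leq C\mathcal D_l$, Young's inequality gives
\[
\mathcal E_k'+c\,\mathcal D_k\leq C\mathcal E_k+C\sum_{l<k}\mathcal D_l+C\norm{N_m}^2_{H^2_xD'}.
\]
We have $\mathcal E_k(0)=0$. The lemma follows from Gronwall's inequality, applied successively for $k=0,1,2$.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $a_m=[f_m]$, and note that $a_0\leq C$. By Lemmas \ref{lemdef} and \ref{lemen} and by \eqref{bil}, there is $C_1\geq1$ such that, for $m\geq1$,
\[
a_m\leq C_1\sum_{j=1}^{m-1}a_ja_{m-j}+C_1\sum_{n=1}^mB^n\Big(a_{m-n}+\sum_{j=0}^{m-n}a_ja_{m-n-j}\Big).
\]
For $0<\rho<1/B$ let $\Sigma_M=\sum_{m=1}^Ma_m\rho^m$, with $\Sigma_0=0$. Multiplying by $\rho^m$ and summing over $1\leq m\leq M$, we get
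\[
\Sigma_M\leq C_1\Sigma_{M-1}^2+\frac{C_1B\rho}{1-B\rho}\big[(a_0+\Sigma_{M-1})+(a_0+\Sigma_{M-1})^2\big].
\]
Choose $\rho$ so small that
\[
\frac{C_1B\rho}{1-B\rho}\big[(a_0+1)+(a_0+1)^2\big]\leq\frac1{4C_1}.
\]
By induction, $\Sigma_M\leq1/(2C_1)$ for every $M$. Hence $a_m\leq\rho^{-m}$. Finally, \eqref{ends} shows that
\[
m!\,f_m(t_1)=w\,(y_0\partial_t+y\cdot\nabla_x+z\cdot\nabla_v)^mF(t_1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{prop2} we may use the same weight $w$ for $F_1$ and $F_2$.

(i) For unit vectors $e_1,\dots,e_m\in\R^7$ we have the polarization identity
\[
\partial_{e_1}\cdots\partial_{e_m}=\frac1{2^mm!}\sum_{\epsilon\in\{\pm1\}^m}\epsilon_1\cdots\epsilon_m\Big(\sum_i\epsilon_i\partial_{e_i}\Big)^m .
\]
Theorem \ref{thm3} then gives $\norm{w\,\partial^\alpha F_j(t_1)}_{L^2}\leq m^m\rho^{-m}\leq(e/\rho)^mm!$ for $|\alpha|=m\geq1$. The bound extends to $t_1=T$ by continuity.

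(ii) Both solutions satisfy
\[
\partial_t^{m+1}F=-v\cdot\nabla_x\partial_t^mF+\sum_{j=0}^m\binom mjQ(\partial_t^jF,\partial_t^{m-j}F).
\]
By induction, all time derivatives of $F_1$ and $F_2$ agree at $t=T$. By (i), the function $h=w(F_1-F_2)$ is analytic on $[\delta,T]$ with values in $L^2_{x,v}$. So it vanishes there, and $\delta>0$ is arbitrary.

(iii) We have $\CT h=\Gamma(wF_1,h)+\Gamma(h,wF_2)$. By \eqref{H1} and \eqref{H2}, $\frac d{dt}\norm h_{L^2}^2\leq C\norm h_{L^2}^2$. Hence $\norm h_{L^2}\leq C\norm{h(t_*)}_{L^2}$ on $K=[t_*,(t_*+T)/2]$. By (i), $h$ extends holomorphically to a rectangular complex neighbourhood $\Omega$ of $[t,(t_*+T)/2]$, where $\norm h_{L^2}\leq M$ for some $M$. We apply the two-constants theorem to the subharmonic function $\log\norm h_{L^2}$ in $\Omega\setminus K$. This gives
\[
\norm{h(t)}_{L^2}\leq M^{1-\vartheta}\big(C\norm{h(t_*)}_{L^2}\big)^\vartheta,
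\]
where $\vartheta\in(0,1)$ is the harmonic measure of $K$ at the point $t$.
\end{proof}

\section{Failure of backward uniqueness for linear equations}\label{s4}

We now prove assertions (i) and (ii) of Theorem \ref{thm2}. In (ii) we take $s=1$, so that in both cases
\begin{equation}\label{nu}
\nu:=\frac{\max\{1,2s\}}\sigma<2s .
\end{equation}
Constants in this section depend only on $d$, $s$ and $\sigma$.

\subsection{A sequence of modes}
Let $J$ be a large integer. For $j\geq J$ put
\[
t_j=-\frac1j,\qquad\Delta_j=t_{j+1}-t_j,\qquad h_j=\frac{\Delta_j}{10},\qquad k_j=2^j .
\]
Let $\iota(j)=1$ if $d=1$ or $j$ is odd, and $\iota(j)=2$ otherwise. Define
\[
\theta_j=k_j\big(x_{\iota(j)}-(t-t_j)v_{\iota(j)}\big),\qquad\ell_j(t)=\ell_j(t_j)-\int_{t_j}^t|k_j(\tau-t_j)|^{2s}d\tau .
\]
The constants are fixed by $\ell_J(t_J)=0$ and $\ell_{j+1}(t_{j+1})=\ell_j(t_{j+1})$; in particular $\ell_j(t_j)\leq0$. Since $\CT\theta_j=0$,
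\begin{equation}\label{mode}
\big(\CT+(-\Delta_v)^s\big)e^{\ell_j+i\theta_j}=0 .
\end{equation}

The intervals $I_j=[t_{j+1}-2h_j,t_{j+1}+2h_j]$ are pairwise disjoint, because $\Delta_j<4\Delta_{j+1}$. We use their outer quarters
\[
I_j^-=[t_{j+1}-2h_j,\,t_{j+1}-h_j],\qquad I_j^+=[t_{j+1}+h_j,\,t_{j+1}+2h_j],
\]
and we set
\[
G_j=\tfrac1{10}\big(0.8^{2s}-0.4^{2s}\big)k_j^{2s}\Delta_j^{1+2s}\geq c\,j^{-6}k_j^{2s}.
\]

\begin{lemma}\label{lemover}
We have $\ell_{j+1}-\ell_j\leq-G_j$ on $I_j^-$ and $\ell_j-\ell_{j+1}\leq-G_j$ on $I_j^+$. Moreover, $\ell_{j+1}(t)\leq-G_j$ for $t\geq t_{j+1}-2h_j$.
\end{lemma}

\begin{proof}
On $I_j$ we have $k_j|t-t_j|\geq0.8\,k_j\Delta_j$ and $k_{j+1}|t-t_{j+1}|\leq0.4\,k_j\Delta_j$. Hence $(\ell_{j+1}-\ell_j)'\geq G_j/h_j$ there. Since $\ell_{j+1}-\ell_j$ vanishes at $t_{j+1}$, the first two bounds follow. For the last one, $\ell_{j+1}$ is decreasing, and at $t=t_{j+1}-2h_j$ we have
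\[
\ell_{j+1}\leq\ell_j\leq-\frac{k_j^{2s}(0.8\Delta_j)^{1+2s}}{1+2s}\leq-G_j .\qedhere
\]
\end{proof}

Fix $\sigma'\in(1,\sigma)$ and a function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, and $|\chi^{(n)}|\leq C^{n+1}(n!)^{\sigma'}$ for all $n$. Let
\[
\chi_j(t)=\chi\Big(\frac{t-t_j+2h_{j-1}}{h_{j-1}}\Big)\,\chi\Big(\frac{t_{j+1}+2h_j-t}{h_j}\Big),
\]
where the first factor is omitted for $j=J$. Thus mode $j+1$ is switched on during $I_j^-$, and mode $j$ is switched off during $I_j^+$. We define
\[
u=\sum_{j\geq J}\chi_je^{\ell_j+i\theta_j}\quad\text{in (i)},\qquad u=\sum_{j\geq J}\chi_je^{\ell_j}\cos\theta_j\quad\text{in (ii)}.
\]

At each time $t<0$, at most two terms are present and at least one has $\chi_j=1$. Their spatial frequencies differ, so $u(t)\not\equiv0$. By Lemma \ref{lemover}, for $j>J$ the $j$-th term of $u^\sharp$ is $O(e^{-G_{j-1}})$, and each derivative costs at most a fixed power of $k_j$. Hence $u$ is bounded, $C^1$ in time and smooth in $(x,v)$ up to $t=0$, and $u(0)=0$. For $s=1$ the $\ell_j$ are polynomials, and $u$ is smooth in all variables.

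\subsection{Construction of the coefficients}
Outside the intervals $I_j^\pm$, the function $u$ solves the unperturbed equation, by \eqref{mode}. There we put $c=0$ and $A=I$.

Fix now one interval $I_*=I_j^\pm$. Exactly two modes are present on it. We write $\ell,\theta$ for the dominant one, whose cutoff equals $1$; it is mode $j$ on $I_j^-$ and mode $j+1$ on $I_j^+$. We write $\tilde\ell,\tilde\theta,\tilde\chi$ for the other one. By Lemma \ref{lemover},
\[
q:=e^{\tilde\ell-\ell}\leq e^{-G_j}\quad\text{on }I_* .
\]

\emph{Case} (i). Let $\zeta=q\,e^{i(\tilde\theta-\theta)}$. On $I_*$ we have
\[
u=e^{\ell+i\theta}(1+\tilde\chi\zeta),\qquad\big(\CT+(-\Delta_v)^s\big)u=e^{\ell+i\theta}\tilde\chi'\zeta .
\]
So \eqref{frac} holds with
\begin{equation}\label{cdef}
c=\frac{\tilde\chi'\zeta}{1+\tilde\chi\zeta}.
\end{equation}

\emph{Case} (ii). The two modes depend on different coordinates. We relabel these so that $\theta$ depends on $v_1$ and $\tilde\theta$ on $v_2$. The functions $\eta=\partial_{v_1}\theta$ and $\tilde\eta=\partial_{v_2}\tilde\theta$ depend only on $t$ and do not vanish on $I_*$. We have
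\[
\partial_{v_1}u=-e^\ell\eta\sin\theta,\qquad\partial_{v_2}u=-e^\ell\tilde\chi q\,\tilde\eta\sin\tilde\theta,\qquad(\CT-\Delta_v)u=e^\ell\tilde\chi'q\cos\tilde\theta .
\]
Let $P$ be the symmetric matrix whose only nonzero entries are
\begin{equation}\label{Pdef}
P_{11}=-\frac{\tilde\chi'q}{\eta^2}\big(\cos\theta\cos\tilde\theta-2\tilde\chi q\sin^2\tilde\theta\big),\qquad P_{12}=P_{21}=-\frac{2\tilde\chi'q}{\eta\tilde\eta}\sin\theta\sin\tilde\theta .
\end{equation}
Multiplying out, we find
\[
P\nabla_vu=e^\ell\tilde\chi'q\,\Big(\frac{\sin\theta\cos\theta\cos\tilde\theta}\eta,\ \frac{2\sin^2\theta\sin\tilde\theta}{\tilde\eta},\ 0,\dots,0\Big).
\]
Since $\cos2\theta+2\sin^2\theta=1$, the divergence of this field in $v$ is $e^\ell\tilde\chi'q\cos\tilde\theta$. So \eqref{kolm} holds with $A=I+P$.

\subsection{Gevrey estimates}
Let $\norm\cdot_{\sigma,*}$ be the norm $\norm\cdot_\sigma$ with $t$ restricted to $I_*$. It is again an algebra norm.

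\begin{lemma}\label{lemgev}
There is $C$ such that, with $L_j=Cj^Ck_j^\nu$, each of the functions
\[
\tilde\chi,\quad\tilde\chi',\quad\eta^{-1},\quad\tilde\eta^{-1},\quad e^{\pm i\theta},\quad e^{\pm i\tilde\theta},\quad e^{G_j}q
\]
has norm $\norm\cdot_{\sigma,*}$ at most $e^{L_j}$.
\end{lemma}

\begin{proof}
We use the elementary bound
\begin{equation}\label{ML}
\sum_{n\geq0}\frac{X^n}{(n!)^\beta}\leq\exp\big(C_\beta X^{1/\beta}\big),\qquad X\geq1,\ \beta>0 .
\end{equation}
On $I_*$, both $|t-t_j|$ and $|t-t_{j+1}|$ are at least $h_j$, and $h_j^{-1}\leq20j^2$. So the $n$-th derivatives of the first four functions are bounded by $(Cj^2)^{n+1}(n!)^{\sigma'}$, and \eqref{ML} applies with $\beta=\sigma-\sigma'$.

Next, $\theta_j^\sharp=k_j(x_{\iota(j)}+t_jv_{\iota(j)})$ does not depend on $t$. Thus the derivatives of order $\alpha$ of the exponentials are bounded by $(2k_j)^{|\alpha|}$, and their norms by $\exp(Ck_j^{1/\sigma})$.

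Finally let $K=k_j^{2s}$ and $t\in I_*$. The function $\tilde\ell-\ell$ extends holomorphically to the disc of centre $t$ and radius $h_j/2$, and its derivative is bounded there by $CK$. For $n\geq1$, Cauchy's estimate on the circle of radius $\frac{h_j}2\frac n{n+K}$ gives
\[
|q^{(n)}(t)|\leq q(t)\big(Cj^2(n+K)\big)^n\leq e^{-G_j}\big[(C'j^2)^nn!+(C'j^2K)^n\big].
\]
We divide by $(n!)^\sigma$ and sum, using \eqref{ML} with $\beta=\sigma-1$ and with $\beta=\sigma$. Since $K^{1/\sigma}\leq k_j^\nu$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, {\rm(i)} and {\rm(ii)}]
By \eqref{nu} we have $L_j/G_j\to0$. Every term in \eqref{Pdef}, as well as $\tilde\chi\zeta$ and $\tilde\chi'\zeta$, is a product of a bounded number of the functions in Lemma \ref{lemgev} and contains the factor $q$. For large $J$, its norm is therefore at most $e^{-G_j/2}\leq\frac12$. Expanding the denominator of \eqref{cdef} in a geometric series, we get
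\[
\norm c_{\sigma,*}+\norm P_{\sigma,*}\leq Ce^{-G_j/2}.
\]
Both $c$ and $P$ contain the factor $\tilde\chi'$, so they vanish to infinite order at the ends of $I_*$. Their extensions by zero have the same norms. Summing over all the intervals gives
\[
\norm c_\sigma+\norm{A-I}_\sigma\leq C\sum_{j\geq J}e^{-G_j/2},
\]
which is less than $\eps$ for large $J$.
\end{proof}

\section{Backward uniqueness at the critical index}\label{s5}

It remains to prove Theorem \ref{thm2}(iii). The argument is of Cauchy--Kovalevskaya type, as in Ukai's Gevrey theory for the Boltzmann equation \cite{Uk}.

\begin{proof}[Proof of Theorem \ref{thm2}{\rm(iii)}]
We regard $u^\sharp$ and $c^\sharp$ as functions on $\R^{2d}$ at each time. They satisfy
\[
\partial_tu^\sharp+\Lambda_tu^\sharp=c^\sharp u^\sharp,\qquad\Lambda_t=|D_v-tD_x|^{2s},
\]
and $c^\sharp$ obeys the same Gevrey bounds as $c$ with a larger constant. Choose $\varphi\in C_0^\infty(\R^{2d})$ with $\sum_{m\in\mathbb Z^{2d}}\varphi(\cdot-m)=1$. The operators $\Pi_m=\varphi(D-m)$ are uniformly bounded on $L^\infty$. Put $u_m=\Pi_mu^\sharp$. All norms below are $L^\infty(\R^{2d})$ norms.

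The operator $\Lambda_t$ is given by
\[
\Lambda_tg=C\int_{\R^d}\frac{2g(x,v)-g(x-ty,v+y)-g(x+ty,v-y)}{|y|^{d+2s}}\,dy .
\]
Splitting the integral at $|y|=\comi m^{-1}$ and using Bernstein's inequality, we get
\[
\norm{\Lambda_tu_m}\leq L\comi m^{2s}\norm{u_m},
\]
with $L$ independent of $m$ and $t$.

For large $|n|$, the reverse Bernstein inequality, applied $N$ times in the direction of the largest component of $n$, gives $\norm{\Pi_nc^\sharp}\leq C^{N+1}|n|^{-N}(N!)^{1/(2s)}$. Optimizing in $N$, we find $\delta>0$ such that $\norm{\Pi_nc^\sharp}\leq Ce^{-\delta|n|^{2s}}$ for all $n$. The term $\Pi_m(\Pi_nc^\sharp\cdot u_l)$ vanishes unless $|n+l-m|\leq C$. Hence
\[
\norm{\Pi_m(c^\sharp u^\sharp)}\leq C\sum_le^{-\delta|m-l|^{2s}}\norm{u_l}.
\]
Since $u_m(0)=0$, Gronwall's inequality gives, for $t\leq0$,
\[
e^{L\comi m^{2s}t}\norm{u_m(t)}\leq C\int_t^0e^{L\comi m^{2s}\tau}\sum_le^{-\delta|m-l|^{2s}}\norm{u_l(\tau)}\,d\tau .
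\]
The function $X(t)=\sup_me^{L\comi m^{2s}t}\norm{u_m(t)}$ is bounded on $[-1,0]$. Because $2s\leq1$, we have $|\comi m^{2s}-\comi l^{2s}|\leq|m-l|^{2s}$. It follows that
\[
X(t)\leq C\int_t^0X(\tau)\,d\tau\qquad\text{for }|t|\leq\frac\delta{2L}.
\]
So $u=0$ on this interval. Its length does not depend on the starting time, and finitely many repetitions cover $[-1,0]$.
\end{proof}

\end{document}
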